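\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\ted}{\operatorname{ted}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\Locate}{\textsc{Locate}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}

\title{Constant-Factor Approximation of Weighted Tree Edit Distance\\ and Dyck Edit Distance in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The weighted edit distance of two ordered labeled trees is the least total cost of node insertions, deletions and relabelings that turn one into the other. Computing it exactly is equivalent to all-pairs shortest paths. The known sub-quadratic approximation algorithms need either unit costs or inputs that are strings.

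For every $\eps>0$ and arbitrary metric costs, we approximate weighted tree edit distance within a constant factor in time $O(n^{1+\eps})$, times the logarithm of the range of the costs. We also approximate Dyck edit distance within a constant factor in time $O(n^{1+\eps})$. The previous bound for that task was $\tO(n^{1.971})$.
\end{abstract}

\section{Introduction}

\noindent{\bf Exact computation of tree edit distance.}
Let $d$ be a metric on $\Sigma\cup\{\emptyset\}$, and consider ordered forests with labels from $\Sigma$. Changing a label from $a$ to $b$ costs $d(a,b)$. Deleting a node labeled $a$, whose children then take its place, costs $|a|=d(a,\emptyset)$, and so does the reverse operation. The \emph{weighted tree edit distance} $\ted_d(T_1,T_2)$ is the least cost of turning $T_1$ into $T_2$. Equivalently~\cite{Tai}, it is the least cost of a \emph{mapping}: a partial matching of the nodes that preserves preorder and postorder, in which a matched pair costs $d(a,b)$ and an unmatched node costs $|a|$. It is a standard way to compare RNA secondary structures, structured documents and parse trees.

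The distance can be computed in time $O(n^3)$~\cite{DMRW}, and the problem is equivalent to all-pairs shortest paths~\cite{BGMW,NPSVXY}. Even for strings with unit costs, a truly sub-quadratic exact algorithm would refute SETH~\cite{BI}.

\smallskip\noindent{\bf Approximation algorithms.}
For strings with unit costs, Chakraborty, Das, Goldenberg, Kouck\'y and Saks~\cite{CDGKS} obtained a constant factor in time $\tO(n^{12/7})$. The time was lowered to $O(n^{1+\eps})$, first for distant strings~\cite{KS20,BR} and then for all strings by Andoni and Nosatzki~\cite{AN}. A recent preprint claims a factor $1+\eps$ in time $n^{1+o(1)}$~\cite{OAI}. For strings with metric costs, sub-quadratic constant-factor algorithms appeared only recently~\cite{MTW,DKK}; the latter gives a factor $3+\eps$ in time $\tO(n^{1.6})$.

For trees with unit costs, a factor $1+\eps$ is possible in time $\tO(n^2)$~\cite{BGHS}, and $3+\eps$ in time $O(n^{1.99})$~\cite{SS}. Hu, Kociumaka, Nogler and Saha~\cite{HKNS} ask what can be achieved in near-linear time, and obtain a factor $(\log n)^{O(1/\eps)}$ in time $O(n^{1+\eps})$, again for unit costs. For trees with metric costs we know of no earlier constant-factor algorithm with sub-quadratic running time.

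The \emph{Dyck edit distance} of a string of brackets of several kinds is the least number of edits that make it well formed. Saha~\cite{Saha} approximated it within a polylogarithmic factor in near-linear time. Kouck\'y and Saks~\cite{KS23} reduced it to string edit distance with a loss of $O(\log n)$. Das, Kociumaka and Saha~\cite{DKS} obtained a constant factor in time $\tO(n^{1.971})$.

\smallskip\noindent{\bf Our results.}
Both problems have constant-factor algorithms with running time arbitrarily close to linear.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there are a constant $C$ and a randomized algorithm as follows. It is given two forests with at most $n$ nodes each, and constant-time access to a metric $d$ whose nonzero values lie in $[1,\Phi]$. In time $O(n^{1+\eps}\log 2\Phi)$ it outputs an upper bound on $\ted_d(T_1,T_2)$. With probability at least $1-n^{-5}$ the bound is at most $C\ted_d(T_1,T_2)$.
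\end{theorem}

\begin{theorem}\label{thm:dyck}
For every $\eps>0$, the Dyck edit distance of a string of length $n$ can be approximated within a constant factor, with high probability, in time $O(n^{1+\eps})$.
\end{theorem}

The factors depend only on $\eps$. They are very large, and we do not optimize them. Theorem~\ref{thm:dyck} comes from a short reduction to strings that loses a factor $O(1/\eps)$. It can be combined with Theorem~\ref{thm:main} or equally with~\cite{AN}. Most of the paper concerns Theorem~\ref{thm:main}.

The central idea is that of~\cite{CDGKS}. Compare one window of the input with all the others. If it has many matches, the triangle inequality certifies many pairs at once (see also~\cite{BEGHS}). If it has few, they show where its neighbors can be matched. We borrow several further ideas. Applying this dichotomy recursively, to sets grown around the matches of a random window, is from~\cite{AN}. Using an algorithm to speed itself up is from~\cite{CDGKS,KS20,BR}. Subforests given by two intervals of the Euler tour appear in~\cite{SS,HKNS}. Lemma~\ref{lem:shift} uses the covering argument of Ruzsa and Chang from additive combinatorics~\cite{Chang}.

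\smallskip\noindent{\bf The framework of the algorithm.}
Assume for now that $d$ takes integer values at most $n^2$; Section~\ref{sec:sum} justifies this. Write a node labeled $a$ as a \emph{run} of opening brackets with indices $1,\dots,|a|$, then its children, then a run of closing brackets with indices $|a|,\dots,1$. All these brackets carry the label $a$. An \emph{arc} joins the two brackets of a node that have the same index. Arcs do not cross. The \emph{type} of a bracket is its direction together with its index.

Let $Z_1,Z_2$ be the strings of the two forests, with $|Z_1|\le|Z_2|$, and let $Z=Z_1Z_2$. It has $O(n)$ runs and length $O(n^3)$, and it is never written out. Put
\[
\delta(a,b)=d(a,b)/\max(|a|,|b|)\in[0,2].
\]

A \emph{frame} $F$ is an interval of positions of $Z$, or a \emph{pair} of intervals $I_1,I_2$ with $\gap F=\min I_2-\max I_1>0$. The intervals are its \emph{sides}. Its \emph{size} is the length of its longest side, and $|F|$ is its number of positions. The \emph{rungs} of a pair are the arcs joining its sides; they are nested. A \emph{shift} $\sigma$ has one integer for each side, and distances between shifts are in the maximum norm. A shift is \emph{admissible} if the translate $F+\sigma$ is a frame. A \emph{subframe} of $F$ is a frame each of whose sides lies in a side of $F$. It inherits shifts from $F$.

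A \emph{map} on $F$ is an increasing partial function $f$ from $F$ to positions of $Z$ that preserves types, and such that $i,j$ in its domain form an arc if and only if $f(i),f(j)$ do. Its \emph{cost} is the number of positions of $F$ where it is undefined, plus the sum of $\delta$ over the labels of the pairs $i,f(i)$. Its \emph{displacement} from $\sigma$ is the maximum of $|f(i)-i-\sigma_a|$, where $a$ is the side containing $i$. Let $\err(F,\sigma)$ be the least $r$ for which some map has cost and displacement at most $r$.

The \emph{marks} of an interval are its positions, and the marks of a pair are its rungs. We solve the following pattern matching problem.

\begin{quote}
$\Locate(F,R,\kappa)$. Here $\kappa\ge n^{-O(1)}$ is real, $F$ is a frame with more than $10\kappa$ marks, and $R$ is a box of shifts that keep $F$ inside $Z$. Output a list of admissible shifts in $R$ such that:
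(1) every listed shift has $\err(F,\sigma)\le A\kappa$;
(2) with high probability, every admissible $\sigma\in R$ with $\err(F,\sigma)\le\kappa$ is within $2\kappa$ of a listed shift.
\end{quote}
We call $A$ the \emph{factor}. The \emph{text} is the union of $F+\sigma$ over $\sigma\in R$. Throughout, $L$ is the size of $F$, and $t$ is the number of runs that begin in the text. Theorem~\ref{thm:main} will be derived from the following.

\begin{theorem}\label{thm:locate}
For every $\eps\in(0,1]$, \Locate{} can be solved with a constant factor in expected time $O(n^\eps(1+tL^\eps))$.
\end{theorem}

\noindent{\bf Conventions.}
Constants may depend on $\eps$, and $n$ is large. The notation $\tO$ hides powers of $\log n$. High probability means failure probability below any desired inverse polynomial in $n$. We omit the rounding of large parameters. A range tree on the nodes, weighted by $|a|$, counts the arcs between two given intervals in time $\tO(1)$; the at most four runs cut by their ends are handled directly. Binary search then finds the $x$-th rung of any pair in time $\tO(1)$. Lists of shifts are also stored in range trees.

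\smallskip\noindent{\bf Organization of the paper.}
Section~\ref{sec:over} outlines the covering phase, and Section~\ref{sec:cover} gives its details. Section~\ref{sec:dp} describes the second phase, a dynamic program. Section~\ref{sec:sum} proves Theorems~\ref{thm:locate} and~\ref{thm:main}. Section~\ref{sec:dyck} treats Dyck edit distance.

\section{Covering algorithm: Overview}\label{sec:over}

Suppose \Locate{} takes time about $tL^\alpha$. Cut $F$ into $O(m)$ pieces of size $O(L/m)$, where $m$ is a tiny power of $L$. There are only $\tO(t)$ shifts worth testing, and for each we can afford any computation polynomial in $m$. The expensive part is comparing the pieces with windows of the text. If each text window takes part in only $m^{\eps/2}$ comparisons, the total is about $tm^{\eps/2}(L/m)^\alpha$. This lowers the exponent whenever $\alpha\ge\eps$. So the problem is to find the pairs of windows used by an unknown good map with few queries to an approximate metric.

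\smallskip\noindent{\bf Dense and sparse pivots.}
Compare a random pivot with all windows. If its ball is large, the ball contains many of the unknown pairs. If it is small, collect the stretches in which the ball is unusually frequent. They form a small set, and because the map is increasing, this set contains both ends of many unknown pairs. We recurse on such sets. This finds all but a polynomially small fraction of the pairs (Lemma~\ref{lem:chain}), which suffices when $\kappa$ is close to $L$.

\smallskip\noindent{\bf Removing the additive error.}
When $\kappa$ is much smaller than $L$, we choose windows longer than $\kappa$. On that scale a good map is a plain translation. Consider all translations that look good according to the pairs found so far. Each is a short alternating sum of a few representatives. Following the representatives leads from a window to its partner, unless the walk gets stuck. The windows where walks get stuck form a small set that we know explicitly. Running the pivot procedure on that set lowers the error by a polynomial factor, and constantly many rounds make it negligible (Lemma~\ref{lem:shift}).

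\smallskip\noindent{\bf Trees and weights.}
A piece of a tree may have two sides of very different lengths. We keep the number of windows small by using only those whose rungs are spread out along both sides. Weights cause some windows to contain many more runs than others. For this reason both lemmas bound the number of queries charged to each single text window.

\section{Covering algorithm: Procedure and analysis}\label{sec:cover}

\subsection{Basic properties of the error}

\begin{proposition}\label{prop:err}
There is an absolute constant $c\ge1$ such that the following hold whenever $\err(F,\sigma)\le r$.
\begin{enumerate}
\item[(a)] $\err(G,\sigma)\le r$ for every subframe $G$, and $\err(F,\sigma')\le r+\|\sigma-\sigma'\|$.
\item[(b)] Some map $f$ of displacement at most $r$ and cost at most $5r$ sends each side into its translate and is undefined on at most $5\lfloor r\rfloor$ positions.
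\item[(c)] If $\sigma$ is admissible, then $\err(F+\sigma,-\sigma)\le cr$ and $\err(F,\sigma+\tau)\le c(r+\err(F+\sigma,\tau))$.
\item[(d)] If $F$ is a pair with both sides longer than $r$, then $\gap(F+\sigma)>-3\lfloor r\rfloor$.
\item[(e)] There are weights $\mu(i)\ge0$ with $\mu(F)\le cr$, and integers $\varphi(i)\in[-r,r]$ of total variation $O(r)$ along $F$, with this property. For every subframe $G$ and every choice of a position $i_a$ in each of its sides, the restriction of $f$ shows that $\err(G,(\sigma_a+\varphi(i_a))_a)\le\mu(G)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is immediate. For (b), drop the first and last $\lfloor r\rfloor$ positions of each side from an optimal map.

For (c), invert $f$, or compose it with a map on $F+\sigma$. Composition uses $\delta(a,a')\le4(\delta(a,b)+\delta(b,a'))$. This is trivial if $\delta(a,b)\ge1/2$. Otherwise $|b|\le2|a|$, and it follows from the triangle inequality for $d$.

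For (d), compare the images under an optimal map of the last mapped position of $I_1$ and the first of $I_2$.

For (e), let $\varphi(i)=f(i)-i-\sigma_a$ where $f$ is defined. Elsewhere copy the value from the nearest mapped position of the same side, or use $0$ if there is none. Between consecutive mapped positions, $\varphi$ falls by at most the number of skipped positions. Hence its total variation is $O(r)$. Let $\mu(i)$ be the cost paid at $i$, plus $|\varphi(i)-\varphi(i-1)|$ if $i-1$ is in the same side.
\end{proof}

\subsection{Finding close pairs with few queries}

In this subsection we have abstract \emph{points}, some of them \emph{text points}, and a function $g$ from ordered pairs of points to $\{0,\dots,H,\infty\}$ with $g(v,v)=0$. Points $u,v$ are \emph{$\ell$-close} if $\min(g(u,v),g(v,u))\le\ell$. We assume:
\begin{equation}\label{eq:tri}
\text{if $\ell<H$ and both $u$ and $v$ are $\ell$-close to some point, then } g(u,v)\le\ell+1.
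\end{equation}
A \emph{query} reveals $g(a,v)$ for a text point $a$, its \emph{pivot}. A procedure has \emph{load} $y$ if, whatever the answers are, each point is the pivot of at most $y$ queries in expectation. Two points are \emph{$h$-joined} if they are connected by a path of at most $h$ queried pairs, each with answer at most $h$. For ordered sets $U,V$, a \emph{chain} is a sequence of pairs in $U\times V$ that increases strictly in both coordinates. Below, $M$ is a large parameter, and the exponent in $M^{O(1)}$ is absolute.

\begin{lemma}\label{lem:chain}
For every $\eps\in(0,1]$ there are $\eta>0$ and $h$ as follows. Let $U,V$ be ordered sets of points, where $V$ consists of text points and $N=|U|+|V|\le M^2$. Let $1\le\ell_0\le H-h$. There is a procedure with time $M^{O(1)}$ and load $M^\eps$ such that, for every fixed chain of $\ell_0$-close pairs, with probability $1-\exp(-M^{\Omega(1)})$ all but $M^{-\eta}N$ of its pairs become $(\ell_0+h)$-joined.
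\end{lemma}

\begin{proof}
Make $U$ and $V$ disjoint by copying points, and order $U$ before $V$. Put $B=M^{\eps/2}$, $z=\lceil1/\eta\rceil$ and $h=2z$.

\emph{One round.} A round receives $S\subseteq U\cup V$ with $|S|\le s$, and a parameter $X\ge M^{2\eta}$. Let $N_\ell(a)=\{v\in S:g(a,v)\le\ell\}$. Draw $BX^5$ uniform points $a\in S$. For each drawn $a\in V$, query $a$ against all of $S$. For each $\ell\in\{\ell_0+1,\ell_0+3,\dots,\ell_0+2z-1\}$ form a \emph{child}: the union of all intervals of $S$ in which $N_{\ell+1}(a)$ has density at least
\[
\lambda=2B|N_{\ell+1}(a)|/s.
\]
A union of intervals has a subcover that uses each point at most twice. So a child has at most $s/B$ points. There are at most $BX^6$ children.

A pair of the chain inside $S$ is \emph{served} if it is joined through a pivot or lies inside a child. Suppose that before some draw the unserved pairs are $(u_1,v_1),\dots,(u_b,v_b)$, in order, with $b\ge s/X$. We show that with probability at least $1/(4zX)$ this draw serves at least $s/(64zBX^3)$ of them.

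Identify points with their positions in $S$. Call an index $i$ \emph{regular} if every index interval $[j,j']$ containing $i$ satisfies
\[
(u_{j'}-u_j)+(v_{j'}-v_j)\le4X(j'-j+1).
\]
By the same subcover argument, the violating intervals cover at most $s/(2X)$ indices. So at least $s/(2X)$ indices are regular.

Since $X^z\ge N$, every $a$ has a value $\ell$ in our list with $|N_{\ell+1}(a)|\le X|N_{\ell-1}(a)|$. Fix an $\ell$ that works for a set $V'$ of at least $s/(2zX)$ points $v_i$ with $i$ regular. Let $E(a)$ be the set of regular $i$ with $v_i\in N_\ell(a)$. Call $a\in V'$ \emph{rich} if $|E(a)|\ge|N_{\ell+1}(a)|/(4zX^2)$, and \emph{poor} otherwise.

To count the poor points, repeatedly pick one, $a$, and discard all poor points in $N_\ell(a)$. This discards at most $|E(a)|\le|N_{\ell-1}(a)|/(4zX)$ points. By~\eqref{eq:tri}, the sets $N_{\ell-1}(a)$ of the picked points are disjoint. So at most $s/(4zX)$ points are poor, and the draw is rich with probability at least $1/(4zX)$.

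Let $a$ be rich. By~\eqref{eq:tri}, both $u_i$ and $v_i$ lie in $N_{\ell+1}(a)$ for $i\in E(a)$.

\emph{Dense case: $\lambda>1/(4X)$.} Then $|E(a)|\ge s/(32zBX^3)$, and these pairs are joined through $a$.

\emph{Sparse case: $\lambda\le1/(4X)$.} Put $q=\lfloor1/(4X\lambda)\rfloor\ge1/(8X\lambda)$. Start with the elements of $E(a)$ as index intervals, and always merge adjacent intervals. While some interval $I\ne[1,b]$ has $|I|<q|I\cap E(a)|$, extend it by one index. In the end the total length is at least $\min(b,q|E(a)|)\ge s/(64zBX^3)$, and $E(a)$ has density at least $1/q$ in each interval $I$. As $I$ contains a regular index, the points $u_i$ with $i\in I$ span at most $4X|I|$ points of $S$. So $N_{\ell+1}(a)$ has density at least $\lambda$ in that span. The same holds for the $v_i$. All these pairs therefore lie in the child.

By a Chernoff bound, fewer than $s/X$ pairs remain unserved after all draws, except with probability $e^{-X}$. Finally, delete from all children every point that lies in more than $X^7$ of them. This affects at most $s/X$ points, and hence at most $s/X$ pairs.

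\emph{Recursion.} Start with $U\cup V$ and recurse on the children. At depth $j$ use $s=N/B^j$ and $X=X_j=M^{2\eta7^j}$. Sets at depth $\lceil4/\eps\rceil$ contain no pair, so we stop there. At depth $j$ there are at most $B^j\prod_{i<j}X_i^6=B^jX_j/X_0$ sets, so at most $2N/X_0$ pairs are lost there. A point lies in at most $\prod_{i<j}X_i^7$ of these sets, and each draw charges it at most one query in expectation. For small enough $\eta$ the load is at most $M^\eps$.
\end{proof}

Now let $\cT$ be a set of text points and $\cP$ a disjoint set of points. Each point has an integer \emph{location} and a \emph{rank} in $\{0,\dots,H\}$. Points $u\in\cP$ and $v\in\cT$ \emph{face} each other at the integer $\sigma$ if $|\loc v-\loc u-\sigma|\le2$. A \emph{$\sigma$-mate} of a point $x$ is a point that faces $x$ at $\sigma$, is $1$-close to $x$, and has rank at most one more than $x$. Let $\mathrm{bad}(\sigma)$ count the points of $\cP\cup\cT$ of rank below $H$ that have no $\sigma$-mate.

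\begin{lemma}\label{lem:shift}
For every $\eps\in(0,1]$ there is $\eta>0$ such that the following holds for every large enough constant $H$. Suppose that in each of $\cP$ and $\cT$ the locations lie in an interval of length $M$, with at most $M^\eta$ points per location. There is a procedure with time $M^{O(1)}$ and load $M^\eps$ that achieves the following with probability $1-\exp(-M^{\Omega(1)})$. For every $\sigma$, among the pairs $(u,v)$ where $u\in\cP$ has rank $0$ and $v$ is a $\sigma$-mate of $u$, all but $M^{-\eta}\,\mathrm{bad}(\sigma)$ are $H$-joined.
\end{lemma}

\begin{proof}
Translate the locations into $[0,M]$, so that only $|\sigma|\le M+2$ matters. Take $\eta\le\eps/4$ such that Lemma~\ref{lem:chain} holds for $\eps/2$ with $8\eta$ in place of $\eta$. Put $Y=M^\eta$, $p=\lceil2/\eta\rceil$, $b_j=M^2/Y^j$ and $H_j=H-2pj$. We run stages $j=0,1,\dots$ until $b_j<1$. Stage $j$ establishes the following for a constant $h_j$ that does not depend on $H$.
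\begin{quote}
$(*_j)$ If $\mathrm{bad}(\sigma)\le b_j$, then all but $b_{j+2}$ of the $1$-close pairs that face each other at $\sigma$ and have both ranks at most $H_j$ are $h_j$-joined.
\end{quote}
The lemma follows by applying $(*_j)$ for the last $j$ with $\mathrm{bad}(\sigma)\le b_j$.

Stage $0$ applies Lemma~\ref{lem:chain} to $\cP$ and $\cT$, ordered by location. The pairs in question split into $O(Y^2)$ chains, which gives $(*_0)$.

Consider stage $j\ge1$. For every integer $|\gamma|\le M+2$ and every point $x$ of rank below $H_{j-1}$, look for a point that faces $x$ at $\gamma$, has rank at most one more than $x$, and is $h_{j-1}$-joined to $x$. Let $\pi_\gamma(x)$ be one such point. If there is none, $x$ is \emph{$\gamma$-stuck}. Let $\Omega$ be the set of $\gamma$ with at most $3b_j$ stuck points. By $(*_{j-1})$, it contains every $\sigma$ with $\mathrm{bad}(\sigma)\le b_j$.

We find $\Gamma\subseteq\Omega$ of size $O(Y)$ such that each $\sigma\in\Omega$ can be written as
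\begin{equation}\label{eq:sum}
\sigma=\gamma_0+(\gamma_1-\gamma_2)+\dots+(\gamma_{2p-1}-\gamma_{2p}),\qquad\gamma_i\in\Gamma.
\end{equation}
Let $S_0=\{0\}$. At step $i$, greedily choose a set $\Gamma_i\subseteq\Omega$ of at most $Y$ elements with disjoint translates $\gamma+S_{i-1}$. If it has $Y$ elements, set $S_i=S_{i-1}+\Gamma_i$ and continue. Since $Y^i=|S_i|=O(iM)$, the process stops by step $p$. The last $\Gamma_i$ is maximal, so $\Omega\subseteq\Gamma_i+S_{i-1}-S_{i-1}$. Let $\Gamma$ be the union of all $\Gamma_i$.

Now query all pairs $v\in\cT$, $u\in\cP$ with $|\loc v-\loc u-\gamma|\le4p+2$ for some $\gamma\in\Gamma$. This has load $O(Y^2)$. Let $U$ be the set of points that are stuck for some $\gamma\in\Gamma$. Let $V$ be the set of points of $\cT$ that lie in $U$ or face a point of $U$ at some $\gamma\in\Gamma$. Then $|U|+|V|=O(Y^3b_j)$. Order both sets by location, and apply Lemma~\ref{lem:chain} with $\ell_0=(4p+1)h_{j-1}+1$.

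To verify $(*_j)$, fix $\sigma$, a representation~\eqref{eq:sum}, and a pair $(u,v)$ as in $(*_j)$. Walk from $u$ by applying $\pi_{\gamma_1},\dots,\pi_{\gamma_{2p}}$ in turn, and walk in the same way from $v$. Every step starts at a rank below $H_{j-1}$. By~\eqref{eq:tri}, $g\le\ell_0$ on all pairs of visited points. If the walk from $u$ finishes, its end $u'$ satisfies $|\loc v-\loc u'-\gamma_0|\le4p+2$. Then $v$ was queried against $u'$, so $u$ and $v$ are joined. The same holds if the walk from $v$ finishes.

Otherwise, let $e\in U$ be the point where the first walk gets stuck, and let $e'$ be the last point of $\cT$ on the second walk. Then $e'\in V$. The differences $\loc e-\loc u$, $\loc e'-\loc u$ and $\loc v-\loc u$ take $O(1)$ values. Classify the pairs $(u,v)$ by these differences, and by the indices of $u$ and $v$ among the points at their locations. There are $O(Y^2)$ classes, and within each class the pairs $(e,e')$ are distinct and form a chain. So at most $O(Y^2)\cdot Y^{-8}\cdot O(Y^3b_j)\le b_{j+2}$ of them fail to be joined. For all others, the two walks complete a path from $u$ to $v$ of constant length, with answers bounded by a constant.
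\end{proof}

\subsection{The procedure}\label{sec:proc}

Assume an algorithm for \Locate{} with factor $A$ and expected time $O(n^\eps(1+tL^\alpha))$, where $\alpha\ge\eps$. All calls to \Locate{} below use it. We are given $F,R,\kappa$ with $t\ge1$ and $L\ge n^{\Omega(1)}$, together with $\tO(t)$ admissible shifts in $R$, the \emph{candidates}.

\smallskip\noindent{\bf Parameters.}
Let $\eps'=\eps^2/30$. Choose $\eta\le\eps'$ and $H$ so that both lemmas hold for $\eps'$, the first with $\ell_0=1$. Let $M_1=L^\beta$, where $\beta$ is a small absolute constant times $\eps$, and let $M_2=M_1^{\eta/10}$. In the \emph{far case}, $\kappa\ge L/M_2$, put $M=M_1$. In the \emph{near case}, $\kappa<L/M_2$, put $M=M_2$. In both cases let
\[
K=M^{\eta/10},\qquad m=M^{\eps/3},\qquad w=L/m,\qquad J=8H4^H.
\]
We also use two sufficiently large constants: a power of two $Q$, and an integer $C_1$.

\smallskip\noindent{\bf Pieces.}
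Remove $\lfloor C_1\kappa\rfloor$ positions from both ends of each side of $F$, or the whole side if it is too short. The removed intervals are \emph{void} pieces. Cut the rest, $F'$, into $O(m)$ \emph{cells} of length at most $3w$, without cutting any arc of length at most $w$ that lies within one side of $F'$. To do so, advance by $w$ and then move past the outermost such arc that spans the cut.

Arcs do not cross, so only $O(m)$ pairs of cells are joined by arcs. For each such pair, the smallest frame with two sides containing these arcs is a piece. A position between two consecutive rungs on one side has its partner between them too. Hence these pieces are disjoint, and no arc leaves them. The remaining $O(m)$ maximal subintervals of cells are also pieces. Every arc between different pieces has an end in a void piece.

For a non-void piece $P$, let $P^+$ be obtained by extending each side $I$ by $\lceil C_1\max(1,|I|/K)\rceil$ at both ends. Call $P$ \emph{interior} if every extended side stays within its side of $F'$. Then $P^+$ is a subframe of $F$, because rungs within one side of $F'$ are longer than $w$.

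Every position $i$ lies in only $O(1)$ extended sides. Indeed, $O(C_1)$ sides of length at most $K$ reach $i$. Among the longer sides that reach $i$ from the right, each is $\Omega(K)$ times longer than the preceding one, and $\log_KL=O(1)$. The same holds on the left. In particular, only $O(1)$ pieces are not interior.

\smallskip\noindent{\bf Tasks.}
A \emph{threshold} is a power of two $r\ge\kappa/m$, possibly less than $1$. For a pair $P$, let $P[x]$ be the smallest pair containing all its rungs except the $x$ outermost and the $x$ innermost. A non-void piece $P$ has \emph{tasks} of two kinds.
\begin{itemize}
\item If $P$ is a pair, let $x=\lfloor Qr\rfloor$. Then $(P[x],r)$ is a task if $P$ has more than $8Qr$ rungs and each side of $P[4x]$ is at least $1/K$ times as long as that side of $P[x]$.
\item The \emph{intervals of $P$} are its sides and, for each task of the first kind, the at most four intervals that form $P\setminus P[x]$. For each such interval $G$, $(G,r)$ is a task if $|G|>8Qr$.
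\end{itemize}
Each piece has $\tO(1)$ tasks. A task $(G,r)$ is \emph{direct} if its piece is not interior or $G$ has size at most $L/M^{2/3}$. For a direct task we call $\Locate(G,R',r)$, where $R'$ gives each side of $G$ its range in $R$, widened by $\kappa$. The text of this call lies in our text. The task is \emph{certified} at every shift within $2r$ of the returned list. The remaining tasks are handled through windows.

\smallskip\noindent{\bf Windows and zones.}
Let $(G,r)$ be a task that is not direct. For each side $I_a$ of $G$, let $s_a$ be the largest power of two not exceeding $\max(1,|I_a|/K)$. Let $(u_as_a,(u_a+k_a)s_a]$ be the smallest interval of this form that contains $I_a$, so $k_a=O(K)$. The \emph{class} of the task is $(r,(s_a,k_a)_a)$. There are $\tO(K^2)$ classes.

Fix a class. A \emph{window} is an integer vector $v$, and $W_j(v)$ has the sides
\[
\big((v_a-j)s_a,\ (v_a+k_a+j)s_a\big].
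\]
Thus $G\subseteq W_0(u)$ and $W_{J+4H}(u)\subseteq P^+$. Fix a side with the largest $s_a$, call it the \emph{long side}, and write $s$ for this $s_a$. The location of a window is its coordinate on the long side. Since the task is not direct,
\begin{equation}\label{eq:s}
s\ge L/(2KM^{2/3})\ge cL/M.
\end{equation}
For a shift $\sigma$, let $[\sigma]$ be the vector of integers nearest to $\sigma_a/s_a$.

A pair $W$ is \emph{$x$-solid} if it has more than $2x$ rungs and each side $a$ of $W[\lfloor x\rfloor]$ has length at least $s_a+\lfloor x\rfloor$. Enlarging the sides preserves this. For vectors $\Delta,p$, the \emph{zone} $(\Delta,p)$ consists of the windows $v$ that satisfy the following for some $0\le\ell\le H$:
\begin{enumerate}
\item[(Z1)] $|v_a-p_a|\le2(\ell+1)\Delta_a$ for each side $a$;
\item[(Z2)] for pairs, $\gap W_J(v)>4(H-\ell)s$;
\item[(Z3)] for pairs, $W_\ell(v)$ is $(Q-5\ell)r$-solid.
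\end{enumerate}
The least such $\ell$ is the rank of $v$.

Let $D_a$ be the distance from side $a$ of $W_J(u)$ to the nearer end of the side of $F$ that contains it. Let $\Delta_a$ be the largest power of two not exceeding $D_a/(20Hs_a)$. Since $D_a\ge C_1(\kappa+s_a)/2$, we have
\begin{equation}\label{eq:Delta}
\Delta_a\ge1+c\kappa/s_a.
\end{equation}
The \emph{pattern zone} $\cP$ of the task is $(\Delta,p)$, where $p_a$ is the multiple of $\Delta_a$ nearest to $u_a$. The window $u$ has rank $0$ in it. For (Z3), note that $G[x]=P[2x]$ has sides at least $4x$ longer than those of $P[4x]$, and the latter have length at least $s_a$. Given $\Delta$, there are $O(1)$ possible $p$, because $D_a=O(\Delta_as_a)$. So a class has $\tO(1)$ pattern zones.

For a pattern zone and a candidate $\sigma$, the \emph{text zone} $\cT$ is $(\Delta,p')$, where $p'_a$ is the multiple of $\Delta_a$ nearest to $p_a+\sigma_a/s_a$. By (Z1), $W_J(v)$ is a subframe of $F$ for $v\in\cP$, and of $F+\sigma$ for $v\in\cT$. In both cases side $a$ stays at distance at least $D_a/2\ge10Hs_a$ from the ends of the enclosing side.

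\smallskip\noindent{\bf Queries.}
The points are the windows of $\cP$ and of $\cT$, regarded as distinct. A \emph{$(j,\rho)$-link} from $u$ to $v$ is a shift $\tau$ with
\[
|\tau_a-s_a(v_a-u_a)|\le js_a\quad\text{for all }a,\qquad\err(W_{J-j}(u),\tau)\le\rho.
\]
The first condition gives $W_{J-2j}(v)\subseteq W_{J-j}(u)+\tau\subseteq W_J(v)$. So by Proposition~\ref{prop:err}(a,c), $-\tau$ is a $(2j,c\rho)$-link from $v$ to $u$. Likewise, a $(j,\rho)$-link followed by a $(j',\rho')$-link sums to a $(j+j',c(\rho+\rho'))$-link.

Put $\Lambda=2c^2A$. For $u\ne v$, let $g(v,u)$ be the least $\ell\in[1,H]$ for which \Locate{} returns a nonempty list when asked for a $(4^\ell,\Lambda^\ell r)$-link from $u$ to $v$, or $\infty$ if there is none. The text of these calls is $W_J(v)$. Think of the coins for all ordered pairs as fixed in advance. Points that are $\ell$-close have $(2\cdot4^\ell,cA\Lambda^\ell r)$-links in both directions, and two such links sum to a $(4^{\ell+1},\Lambda^{\ell+1}r)$-link. So with high probability~\eqref{eq:tri} holds, and points with a $(1,r)$-link are $1$-close.

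For each distinct pair $(\cP,\cT)$ that arises, we run Lemma~\ref{lem:chain} in the far case, with both zones ordered by location, and Lemma~\ref{lem:shift} in the near case. For $H$-joined points $u,v$, summing the returned shifts along a path gives a $(J/4,\rho^*)$-link $\tau(u,v)$, where $\rho^*$ is a fixed constant times $r$.

Put $r^*=c(c\rho^*+r)$. For each $v\in\cT$ we also call \Locate{} on $W_{J/2}(v)$ with threshold $r^*$ and shifts $|\tau_a|\le Js_a/2$. The result is the \emph{self-list} of $v$. The constants $\Lambda$ and $r^*/r$ do not depend on $Q$. So for large $Q$, the frames in all our calls have enough marks.

When testing a candidate $\sigma$, the task $(G,r)$ is \emph{certified} at a shift $\sigma'$ if $v=u+[\sigma']$ lies in the text zone for $\sigma$, is $H$-joined to $u$, and $\sigma'-\tau(u,v)$ is within $2r^*$ of the self-list of $v$.

\subsection{Correctness of the covering}

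\begin{lemma}\label{lem:few}
In a class of pairs, fix one coordinate of a window. Then only $O(K^2)$ windows satisfy (Z2) and (Z3) for some $\ell\le H$, and they can be listed in time $\tO(K^2)$. Consequently, in any class, each position lies in $W_J(v)$ for $O(K^3)$ windows $v$ that belong to zones.
\end{lemma}

\begin{proof}
By symmetry, fix $v_1$, and let $I$ be the first side of $W_H(v)$. The arcs that open in $I$ and close beyond $I$ are nested, and the rungs of $W_H(v)$ are consecutive among them. By solidity, the left ends of these rungs span an interval of length at least $s_1$, which contains a multiple $y$ of $s_1$. So the first of the nested arcs that opens at or after $y$ is a rung. There are $O(K)$ choices for $y$, and the right end of that arc leaves $O(K)$ choices for $v_2$.
\end{proof}

Thus a zone has $O(K^2)\le M^\eta$ points per location, and its locations span at most $L/s\le M$. The hypotheses of Lemmas~\ref{lem:chain} and~\ref{lem:shift} are met.

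\begin{lemma}\label{lem:move}
Let $\cT$ be the text zone for $\cP$ and $\sigma$. Let $v\in\cP$ have rank $\ell<H$, and suppose that $\|\sigma'-\sigma\|\le c\kappa$ and $\err(W_J(v),\sigma')\le r$. If $v'=v+[\sigma']$ satisfies (Z2) for $\ell+1$, then $v'\in\cT$, its rank is at most $\ell+1$, and $\sigma'$ is a $(1,r)$-link from $v$ to $v'$. In the near case the condition on (Z2) always holds. The same is true with $\cP,\cT$ exchanged and $\sigma$ negated.
\end{lemma}

\begin{proof}
By~\eqref{eq:Delta}, $v'_a-p'_a$ differs from $v_a-p_a$ by at most $\Delta_a/2+1/2+c\kappa/s_a\le2\Delta_a$. This gives (Z1). The link is immediate.

For (Z3), let $x=(Q-5\ell)r$ and $y=\lfloor x-5r\rfloor\le\lfloor x\rfloor-5\lfloor r\rfloor$. By Proposition~\ref{prop:err}(b), all but $5\lfloor r\rfloor$ rungs of $W_\ell(v)$ are mapped to rungs of $W_{\ell+1}(v')$. The $(y+1)$-th mapped rung from the outside is among the $\lfloor x\rfloor+1$ outermost rungs, and similarly from the inside. On side $a$, the images of these two rungs span at least $s_a+\lfloor x\rfloor-2\lfloor r\rfloor\ge s_a+y$ positions. So $W_{\ell+1}(v')$ is $(x-5r)$-solid.

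In the near case $c\kappa\le s$ by~\eqref{eq:s}. If both sides of $W_J(v)$ lie in one side of $F$, the gap changes by at most $2c\kappa+s\le3s$. Otherwise the sides of $W_J(v')$ lie in different sides of the frame $F+\sigma$, and their distances from the ends give a gap of more than $10Hs$. The reverse direction is identical.
\end{proof}

Fix a candidate $\sigma$ with $\err(F,\sigma)\le\kappa$, and take $f,\mu,\varphi$ from Proposition~\ref{prop:err}(e). An \emph{offset} is a multiple of $\max(1,\lfloor\kappa/m\rfloor)$ in $[-\kappa,\kappa]$. For each side of a piece $P$, round the value of $\varphi$ at its first position toward zero to an offset, and add it to $\sigma$. Call the resulting shift $\sigma_P$. Put $c_P=\mu(P^+)+\kappa/m$ if $P$ is interior, and $c_P=\mu(P)+\kappa/m$ otherwise. Then $\err(P,\sigma_P)\le c_P$, and for interior pieces also $\err(P^+,\sigma_P)\le c_P$. By the bounded overlap of the extended sides,
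\begin{equation}\label{eq:cP}
\textstyle\sum_Pc_P=O(\kappa).
\end{equation}
A task $(G,r)$ of $P$ is \emph{due} if $r\ge c_P$. It is \emph{missed} if it is due but not certified at $\sigma_P$.

\begin{theorem}\label{thm:cover}
(1) If $(G,r)$ is certified at $\sigma'$, then $\err(G,\sigma')=O(r)$.
(2) With high probability, for every candidate with $\err(F,\sigma)\le\kappa$, the thresholds of the missed tasks sum to at most $\kappa$.
\end{theorem}

\begin{proof}
Part (1) is clear for direct tasks. For the others, put $\tau=\tau(u,v)$. We have $\err(G,\tau)\le\rho^*$ and $G+\tau\subseteq W_{J/2}(v)$. Also $\err(W_{J/2}(v),\sigma'-\tau)\le(A+2)r^*$. Apply Proposition~\ref{prop:err}(c).

For (2), let $(G,r)$ be due. If $G=P[x]$, then Proposition~\ref{prop:err}(d) gives $\gap(G+\sigma_P)>2x-3\lfloor r\rfloor\ge0$. So $\sigma_P$ is admissible for $G$, and direct tasks are not missed.

Let the task not be direct, and put $v=u+[\sigma_P]$. For a pair, the same argument applied to $P^+$ gives $\gap(G+\sigma_P)>C_1(s_1+s_2)$, so $v$ satisfies (Z2). By Lemma~\ref{lem:move}, $v\in\cT$ has rank at most $1$ and is $1$-close to $u$. Suppose that $u$ and $v$ are $H$-joined, and put $\tau=\tau(u,v)$. Then $\err(W_{J/2}(v),-\tau)\le c\rho^*$ and $W_{J/2}(v)-\tau\subseteq W_J(u)$. Hence $\err(W_{J/2}(v),\sigma_P-\tau)\le r^*$, and the task is certified.

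It remains to count due tasks whose pair $(u,v)$ is not joined. Fix a class and a pattern zone; there are $\tO(K^2)$ choices. The long sides of its tasks have lengths between $Ks$ and $2Ks$. So tasks of different pieces have different locations, and $\tO(1)$ tasks share a location.

\emph{Near case.} Let $\bar\sigma$ be the long coordinate of $[\sigma]$. Since $c\kappa\le s$, the window $v'$ in Lemma~\ref{lem:move} is always a $\bar\sigma$-mate. In particular each pair $(u,v)$ is of the kind treated by Lemma~\ref{lem:shift}. Moreover, every window $y\in\cP$ of rank below $H$ with $\mu(W_J(y))\le r$ has a mate. By Lemma~\ref{lem:few}, only $O(K^3\kappa/r)$ windows have larger weight. The same holds in $\cT$, since $\err(F+\sigma,-\sigma)\le c\kappa$. Thus $\mathrm{bad}(\bar\sigma)=O(K^3\kappa/r)$, and $\tO(M^{-\eta}K^3\kappa/r)$ tasks are missed. Over all classes and zones, the thresholds sum to $\tO(K^5M^{-\eta}\kappa)\le\kappa$.

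\emph{Far case.} Take one due task from each piece at a time, and sort these tasks by location. The increasing map $f$ sends at least half of the long side of each task to within $O(Ks)$ of $s\loc v$. So keeping every $C$-th task, for a large constant $C$, gives a chain. The pairs $(u,v)$ therefore split into $\tO(1)$ chains. The two zones have $O(K^2L/s)$ points, and $r=O(Ks)$. By Lemma~\ref{lem:chain}, the thresholds sum to $\tO(K^5M^{-\eta}L)\le L/K$. In this case $K=M_2$, so this is at most $\kappa$.
\end{proof}

\subsection{Running time of the covering}

\begin{theorem}\label{thm:time}
The procedure takes expected time $O(n^\eps tL^\alpha m^{-\eps/2})$. Afterwards, a certification can be checked in time $\tO(M^{O(1)})$.
\end{theorem}

\begin{proof}
The $\tO(1)$ tasks of non-interior pieces cost $\tO(n^\eps tw^\alpha)$. The $\tO(m)$ small direct tasks cost $O(n^\eps tL^\alpha/m^2)$ each.

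For a fixed pattern zone, a window belongs to $O(1)$ text zones. So in expectation $W_J(v)$ is the text of $O(M^{\eps'})$ calls, each on a frame of size $O(w)$. By Lemma~\ref{lem:few}, the numbers of runs that begin in these texts sum to $O(K^3t)$ over $v$. Over all classes and pattern zones, the terms proportional to the number of runs add up to
\[
\tO(K^5M^{\eps'}n^\eps tw^\alpha)=\tO(n^\eps tL^\alpha m^{\eps/5-\alpha}).
\]
There are $\tO(K^2t)$ pairs of zones. So all other work, including the additive $O(n^\eps)$ per call, takes time $\tO(n^\eps tM^{O(1)})$. We choose $\beta$ so that this $M^{O(1)}$ is at most $L^{\eps/3}$. Logarithms are absorbed because $m\ge n^{\Omega(1)}$.
\end{proof}

\section{Assembling the certified frames}\label{sec:dp}

Define $\err^-$ like $\err$, but require only that the map increase within each side and send arcs to arcs. Let $\mathrm{exc}(\sigma)$ be the amount, if positive, by which the number of arcs inside $F+\sigma$ exceeds the number inside $F$, and $0$ otherwise.

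\begin{lemma}\label{lem:glue}
(1) Let $F$ be partitioned into intervals $I_1<\dots<I_k$, grouped into subframes $G$, and let $y_1,\dots,y_k$ be integers. Let $x$ be the number of arcs between different subframes. Then
\[
\err^-(F,\sigma)=O\Big(x+\max_i|y_i|+\sum_i|y_{i+1}-y_i|+\sum_G\err^-(G,\sigma+y)\Big).
\]
(2) For admissible $\sigma$, $\err(F,\sigma)=O(\err^-(F,\sigma)+\mathrm{exc}(\sigma))$, and $\mathrm{exc}(\sigma)\le5\err(F,\sigma)$.
\end{lemma}

\begin{proof}
(1) As in Proposition~\ref{prop:err}(b), restrict the maps of the subframes so that each $I_i$ goes into its translate by $\sigma+y_i$. Within a side of $F$, drop the positions whose images are not to the right of all earlier translates. Let $b_i$ be the amount by which the right end of the $i$-th translate lags behind the furthest right end so far. The number dropped from $I_i$, plus $b_i$, is at most $b_{i-1}+|y_i-y_{i-1}|$, and this telescopes. Finally drop the ends of the $x$ arcs.

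(2) Restrict the map so that each side goes into its translate. It is now increasing on all of $F$. All but $O(\err^-(F,\sigma))+\mathrm{exc}(\sigma)$ arcs inside $F+\sigma$ are images of arcs. Drop the preimages of the ends of the others. The bound on $\mathrm{exc}$ follows from Proposition~\ref{prop:err}(b).
\end{proof}

\noindent{\bf Values of pieces.}
A void piece has value $\val(P,\sigma')=|P|$. For an interval $G$ of a non-void piece, $\val(G,\sigma')$ is the minimum of $|G|$ and all $r$ such that $(G,r)$ is certified at $\sigma'$. For a pair $P$, $\val(P,\sigma')$ is the least of the following:
\begin{itemize}
\item the number of rungs plus the values of the two sides;
\item for a task $(P[x],r)$ certified at $\sigma'$, the sum of $r$ and the values of the intervals of $P\setminus P[x]$.
\end{itemize}
In the second option, only the $2x=O(r)$ discarded rungs join different parts. So Theorem~\ref{thm:cover}(1) and Lemma~\ref{lem:glue}(1) give
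\begin{equation}\label{eq:sound}
\err^-(P,\sigma')=O(\val(P,\sigma')).
\end{equation}

Conversely, with high probability every candidate with $\err(F,\sigma)\le\kappa$ satisfies
\begin{equation}\label{eq:complete}
\textstyle\sum_P\val(P,\sigma_P)=O(\kappa).
\end{equation}
To see this, take an interval $G$ of $P$. Let $r\ge c_P$ be the first threshold for which $(G,r)$ is certified at $\sigma_P$ or $|G|\le8Qr$. The value is $O(r)$, and either $r\le2c_P$ or $(G,r/2)$ is missed.

For a pair $P$, let $r\ge c_P$ be the first threshold for which $(P[\lfloor Qr\rfloor],r)$ is a certified task or $P$ has at most $8Qr$ rungs. Each threshold in $[c_P,r)$ either belongs to a missed task or violates the length condition for tasks. Only $O(1)$ thresholds violate it, since a side can shrink by a factor $K$ only $O(1)$ times. So $r$ is at most a constant times the sum of $c_P$ and the missed thresholds of $P$. The value of $P$ is $O(r)$ plus the values of at most four intervals. Now~\eqref{eq:complete} follows from~\eqref{eq:cP} and Theorem~\ref{thm:cover}(2).

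\smallskip\noindent{\bf Computing the minimum.}
Assign offsets $y_1,y_2,\dots$ to the sides of the pieces from left to right, and define
\[
\Val(\sigma)=\mathrm{exc}(\sigma)+\min_y\Big(\sum_i|y_{i+1}-y_i|+\sum_P\val(P,\sigma+y)\Big).
\]
There are $O(m)$ variables with $O(m)$ values each. Every term involves one variable, two consecutive variables, or the two sides of a pair, and the pairs do not cross. So a dynamic program over intervals of variables, indexed by the values of the first and last variable, finds the minimum in $m^{O(1)}$ steps.

Lemma~\ref{lem:glue} and~\eqref{eq:sound} give $\err(F,\sigma)=O(\kappa+\Val(\sigma))$. If $\err(F,\sigma)\le\kappa$, the offsets that define the shifts $\sigma_P$ have total variation $O(\kappa)$, so~\eqref{eq:complete} gives $\Val(\sigma)=O(\kappa)$. Comparing $\Val(\sigma)$ with a suitable multiple of $\kappa$ proves the following.

\begin{lemma}\label{lem:test}
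Let $F$ be partitioned into $O(m)$ non-crossing pieces, so that every arc between pieces has an end in a void piece. Given values satisfying~\eqref{eq:sound}, an admissible shift $\sigma$ can be tested with $\tO(m^{O(1)})$ steps and evaluations of $\val$. The test accepts only if $\err(F,\sigma)=O(\kappa)$. It accepts if $\err(F,\sigma)\le\kappa$ and~\eqref{eq:complete} holds.
\end{lemma}

\section{Summing up}\label{sec:sum}

\noindent{\bf Choosing the candidates.}
Sample $O(\log n)$ marks of $F$. A run contains at most one position of each type. So there are $O(t+1)$ ways to send a given mark into the text while preserving types and, for a rung, the arc. Each way defines a shift. For each such shift, take as a candidate one admissible shift of $R$ within $\kappa$ of it, if there is one.

Let $\sigma\in R$ be admissible with $\err(F,\sigma)\le\kappa$. The map of Proposition~\ref{prop:err}(b) is defined on at least half the marks. So with high probability, simultaneously for all such $\sigma$, some candidate lies within $2\kappa$ of $\sigma$. That candidate has error at most $3\kappa$. Hence testing the candidates with threshold $3\kappa$ solves \Locate.

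\begin{lemma}\label{lem:base}
\Locate{} can be solved with a constant factor in time $\tO\big((t+1)(\min(t,L)+2)^{O(1)}\big)$.
\end{lemma}

\begin{proof}
We test a candidate $\sigma$ with threshold $\kappa$. Let $m=O(\min(t,L)+1)$ be the number of runs that meet $F+\sigma$. Call a run \emph{short} if its length is at most $\kappa/m$, and \emph{long} otherwise.

Suppose $\err(F,\sigma)\le\kappa$. For each $z$, at most $mz$ positions of $F+\sigma$ have index at most $z$. So at most $mz+5\kappa$ positions of $F$ do. With $z=\kappa/m$, short runs occupy at most $6\kappa$ positions of $F$. With $z=\lfloor\kappa/m\rfloor+1$, at most $6m+4$ long runs meet $F$. We list the long runs by range maximum queries, and reject if there are more.

The short runs form $O(m)$ intervals, which are the void pieces. Split the part of each long run that lies in $F$ into $O(1)$ fragments, so that each fragment either has no partners in $F$ or has exactly one other fragment as its set of partners. These fragments and pairs of fragments are the other pieces.

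Let $P$ be such a piece, and let $b$ be a node with a run that meets $F+\sigma$. Send each position of $P$ to the position of $b$ of the same type, where it exists. This map is a translation by some shift $\tau_b$, and its cost is computable in constant time. Let $\val(P,\sigma')$ be the minimum of $|P|$ and, over all $b$, this cost plus $\|\sigma'-\tau_b\|$. Then~\eqref{eq:sound} holds.

For~\eqref{eq:complete}, let $r=\mu(P)+\kappa/m$. Suppose that $f$ sends indices $i<i'$ of one fragment to different runs. Their displacements differ by at least the length of the run that receives $i$, which is at least $i$. So $i\le2r$. Since $f$ also preserves arcs, it agrees with the map to a single node $b$ on all but $O(r)$ positions of $P$. Either $|P|=O(r)$, or this map has cost $O(r)$ and $\|\sigma_P-\tau_b\|\le r$. Now apply Lemma~\ref{lem:test}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:locate}]
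Lemma~\ref{lem:base} gives time $O(n^\eps(1+tL^\alpha))$ for some absolute constant $\alpha$. Suppose we have this bound for some $\alpha\ge\eps$. If $t=0$, or if $L\le n^{\eps/C}$ for a large absolute constant $C$, use Lemma~\ref{lem:base}. Otherwise choose the candidates, run the procedure of Section~\ref{sec:proc}, and apply Lemma~\ref{lem:test} to each candidate.

By Theorem~\ref{thm:time}, the expected time is $O(n^\eps(1+tL^{\alpha-\zeta}))$, where $L^\zeta=M_2^{\eps^2/6}$. The constant $\zeta>0$ depends only on $\eps$. So after constantly many repetitions the exponent is below $\eps$. The factor remains constant, and all thresholds remain $n^{-O(1)}$.
\end{proof}

\begin{proposition}\label{prop:ted}
The quantity $D=|Z_2|-|Z_1|+\err(Z_1,|Z_1|)$ satisfies $D\le6\ted_d(T_1,T_2)=O(D)$.
\end{proposition}

\begin{proof}
Take an optimal mapping. For matched nodes labeled $a,b$, match their brackets of index at most $\min(|a|,|b|)$. Since $\big||a|-|b|\big|\le d(a,b)$, at most $2\ted_d$ positions of $Z$ stay unmatched. This number bounds both the displacement and $|Z_2|-|Z_1|$. The $\delta$-terms sum to at most $2\ted_d$. Hence $D\le6\ted_d$.

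Conversely, Proposition~\ref{prop:err}(b) gives a map into $Z_2$ that matches all but $O(D)$ arcs of each string. Identify nodes with their labels in the notation $|u|$ and $d(u,v)$. If $o_{uv}$ arcs of node $u$ go to arcs of node $v$, put $y_{uv}=o_{uv}/\max(|u|,|v|)$. This is a fractional bipartite matching. It is therefore the average of a distribution on matchings in its support. Each of them is a mapping, because the map is increasing and runs are disjoint intervals.

The expected cost of the matched pairs is $\sum y_{uv}d(u,v)=\sum o_{uv}\delta(u,v)=O(D)$. The expected cost of leaving $u$ unmatched is
\[
|u|\Big(1-\sum_vy_{uv}\Big)\le\Big(|u|-\sum_vo_{uv}\Big)+\sum_vy_{uv}d(u,v).
\]
These terms sum to $O(D)$, and so do the corresponding terms for $T_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First test whether the forests are equal. If not, try $k=1,2,4,\dots$ up to $4n\Phi$, using the integer metric $d_k=\min(\lceil nd/k\rceil,n^2)$. If $\ted_d\le k$, then $\ted_{d_k}\le3n$, and so $D\le18n$.

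Accept $k$ if $|Z_2|-|Z_1|\le18n$ and, in addition, either $|Z_1|\le180n$ or $\Locate(Z_1,\{|Z_1|\},18n)$ returns a nonempty list. Acceptance implies $\ted_{d_k}\le C'n<n^2$ for a constant $C'$. An optimal mapping for $d_k$ then uses no truncated cost, so $\ted_d\le C'k$. Output $C'k$ for the least accepted $k$, or $2n\Phi$ if there is none.

Here $t=O(n)$ and $L=O(n^3)$, so each call takes expected time $O(n^{1+4\eps})$. Stop a call after twice that bound, and repeat it $O(\log n)$ times. Rescaling $\eps$ finishes the proof.
\end{proof}

\section{Dyck edit distance}\label{sec:dyck}

Let $D(x)$ be the least number of unmatched brackets in a non-crossing matching of opening brackets to later closing brackets of the same kind. The Dyck edit distance lies between $D(x)/2$ and $D(x)$. A \emph{block} is a maximal substring of brackets of one direction. The \emph{height} of a position is the number of opening brackets up to it minus the number of closing brackets.

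Earlier reductions to strings work through logarithmically many levels of peaks of the height function~\cite{Saha,KS23}. We handle polynomially many peaks at once. As in~\cite{BO,DKS}, heights restrict where the string needs to be split.

Applied to forests of isolated nodes, Theorem~\ref{thm:main} gives constant-factor upper bounds on the insertion--deletion distance of strings. We repeat each call $O(\log n)$ times and take the minimum.

\begin{lemma}\label{lem:blocks}
If $x$ has $p$ blocks, then an upper bound on $D(x)$ that is $O(D(x))$ with high probability can be found in time $\tO(p^{O(1)}|x|^{1+\eps})$.
\end{lemma}

\begin{proof}
A stack detects $D(x)=0$. Otherwise try all powers of two $k$ and return the least bound found. Consider the $k$ with $D(x)\le k<2D(x)$. Group the pairs of an optimal matching into \emph{bundles} according to the two blocks they join. There are $O(p)$ bundles, as pairs do not cross. Each bundle spans two intervals, and all these intervals are disjoint.

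We claim that the ends of these intervals have heights within $O(k)$ of the height of some block boundary. Note that the heights of partners, and those of consecutive matched positions, differ by $O(k)$.

Let $(i,j)$ be the outermost pair of a bundle. Then $i$ is the first matched position of its block, or $j$ is the last of its block. Otherwise the matched positions just before $i$ and just after $j$ would be partners in the same bundle. This proves the claim for outermost pairs. Now let $(i,j)$ be the innermost pair. Either $i$ is the last matched position of its block, or the next matched position begins the outermost pair of another bundle. The claim follows in both cases.

Height is strictly monotone on a block. So the positions allowed by the claim form $O(p^2)$ intervals of length $O(k)$. Place cut points at the ends of these intervals and at spacing $\max(1,\lfloor k/p\rfloor)$ inside them. This gives $O(p^3)$ cut points. Shrinking the intervals of all bundles to cut points loses $O(k)$ pairs in total.

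Consider every opening interval and every later closing interval that lie within blocks and have cut points as ends. Estimate the distance between the first and the reverse of the second, ignoring directions. A dynamic program over pairs of cut points then finds the cheapest non-crossing family of disjoint such pairs, where each uncovered position costs $1$. Its cost is an upper bound on $D(x)$, and the shrunken bundles show that it is $O(k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyck}]
Match the brackets with a stack, ignoring their kinds, and delete those left over. There are at most $D(x)$ of them, and each deletion changes $D$ by at most $1$. So we may assume that $x$, with kinds ignored, is the bracket string of a forest.

Let $m=n^\eps$. In one round, remove all maximal subtrees $S_1,S_2,\dots$ with at most $m$ leaves, and let $x'$ be the rest. Each $S_i$ has at most $2m$ blocks, so we estimate $D(S_i)$ by Lemma~\ref{lem:blocks}. Every leaf of $x'$ had more than $m$ leaves below it. Hence nothing remains after $O(1/\eps)$ rounds. Output the sum of all estimates. This is an upper bound, since $D(x)\le D(x')+\sum_iD(S_i)$.

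Fix an optimal matching of $x$. Suppose that it leaves $a_i$ brackets of $S_i$ unmatched, and matches $b_i$ of them outside $S_i$. Consider the prefix of $S_i$ that ends at the last closing bracket matched outside. Every matched opening bracket of this prefix has its partner in the prefix. The prefix also has at least as many opening as closing brackets. So the closing brackets matched outside number at most the unmatched opening brackets. Together with the symmetric statement, this gives $b_i\le a_i$. Restricting the matching now yields
\[
\sum_iD(S_i)\le\sum_i(a_i+b_i)\le2D(x),\qquad D(x')\le D(x)-\sum_ia_i+\sum_ib_i\le D(x).
\]
Each round therefore contributes $O(D(x))$. The total time is $n^{1+O(\eps)}$, and we rescale $\eps$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AN} A. Andoni and N. S. Nosatzki. Edit distance in near-linear time: it's a constant factor. FOCS 2020.
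\bibitem{BI} A. Backurs and P. Indyk. Edit distance cannot be computed in strongly subquadratic time (unless SETH is false). STOC 2015.
\bibitem{BO} A. Backurs and K. Onak. Fast algorithms for parsing sequences of parentheses with few errors. PODS 2016.
\bibitem{BEGHS} M. Boroujeni, S. Ehsani, M. Ghodsi, M. Hajiaghayi and S. Seddighin. Approximating edit distance in truly subquadratic time: quantum and MapReduce. SODA 2018.
\bibitem{BGHS} M. Boroujeni, M. Ghodsi, M. Hajiaghayi and S. Seddighin. $1+\eps$ approximation of tree edit distance in quadratic time. STOC 2019.
\bibitem{BR} J. Brakensiek and A. Rubinstein. Constant-factor approximation of near-linear edit distance in near-linear time. STOC 2020.
\bibitem{BGMW} K. Bringmann, P. Gawrychowski, S. Mozes and O. Weimann. Tree edit distance cannot be computed in strongly subcubic time (unless APSP can). ACM Trans. Algorithms 16(4), 2020.
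\bibitem{CDGKS} D. Chakraborty, D. Das, E. Goldenberg, M. Kouck\'y and M. Saks. Approximating edit distance within constant factor in truly sub-quadratic time. FOCS 2018; J. ACM 67(6), 2020.
\bibitem{Chang} M.-C. Chang. A polynomial bound in Freiman's theorem. Duke Math. J. 113(3), 2002.
\bibitem{DKK} D. Das, E. Kipouridis and T. Kociumaka. Metric weighted edit distance: $(3+\eps)$-approximation in $\tO_\eps(N^{1.6})$ time. arXiv:2609.20796, 2026.
\bibitem{DKS} D. Das, T. Kociumaka and B. Saha. Improved approximation algorithms for Dyck edit distance and RNA folding. ICALP 2022.
\bibitem{DMRW} E. Demaine, S. Mozes, B. Rossman and O. Weimann. An optimal decomposition algorithm for tree edit distance. ACM Trans. Algorithms 6(1), 2009.
\bibitem{HKNS} B. Hu, T. Kociumaka, J. Nogler and B. Saha. Tree edit distance: near-linear-time approximate, sublinear, and dynamic. arXiv:2610.22250, 2026.
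\bibitem{KS20} M. Kouck\'y and M. Saks. Constant factor approximations to edit distance on far input pairs in nearly linear time. STOC 2020.
\bibitem{KS23} M. Kouck\'y and M. Saks. Simple, deterministic, fast (but weak) approximations to edit distance and Dyck edit distance. SODA 2023.
\bibitem{MTW} E. Mader, B. Tavasoli and J. Wang. A strongly subquadratic $(3+\eps)$-approximation for weighted edit distance over arbitrary metrics. arXiv:2609.14873, 2026.
\bibitem{NPSVXY} J. Nogler, A. Polak, B. Saha, V. Vassilevska Williams, Y. Xu and C. Ye. Faster weighted and unweighted tree edit distance and APSP equivalence. STOC 2025.
\bibitem{OAI} OpenAI. An almost-linear approximation scheme for edit distance. Preprint, github.com/openai/math, 2026.
\bibitem{Saha} B. Saha. The Dyck language edit distance problem in near-linear time. FOCS 2014.
\bibitem{SS} M. Seddighin and S. Seddighin. $3+\eps$ approximation of tree edit distance in truly subquadratic time. ITCS 2022.
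\bibitem{Tai} K.-C. Tai. The tree-to-tree correction problem. J. ACM 26(3), 1979.
\end{thebibliography}

\end{document}
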